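\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\id}{\operatorname{id}}
\newcommand{\K}{\mathbb K}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Z}{\mathcal Z}
\newcommand{\R}{\mathcal R}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Shape classification without nuclearity]{Shape theory and classification of non-nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the reduced $C^*$-algebra of a free group on $n\geq 2$ generators is shape equivalent to a simple nuclear $C^*$-algebra. More generally, we characterise the unital, separable, simple, exact, $\Z$-stable UCT algebras with a unique trace that have the shape of a simple nuclear algebra, and we classify them up to shape equivalence by the Elliott invariant. The proof also shows that $C^*_r(G)$ is MF for every exact hyperlinear group $G$ which carries a conditionally negative definite function $\psi$ with $e^{-\psi}$ summable. This includes all discrete subgroups of $SO(n,1)$ and $SU(n,1)$.
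\end{abstract}

\maketitle

\section{Introduction}

Shape theory, \cite{EK}, \cite{B}, studies a separable $C^*$-algebra through the homotopy type of an approximating inductive system. By a theorem of Dadarlat, \cite{D}, two algebras have the same shape precisely when they are homotopy equivalent through asymptotic homomorphisms, with no suspension or stabilisation. Manuilov and Thomsen proved in \cite{MT2} that an algebra which is shape dominated by a nuclear one has a very good extension theory: all its extensions are semi-invertible, and they are classified by $E$-theory. They were motivated by the non-invertible extensions of $C^*_r(\mathbb F_n)$ found by Haagerup and Thorbj\o rnsen, \cite{HT}.

Their theorem raises the question of which algebras have the shape of a nuclear one. Contractible algebras do, but the motivating example seems to be as far from this as possible. Its trace is not amenable, so there is no unital completely positive asymptotic homomorphism from $C^*_r(\mathbb F_n)$ to a nuclear algebra with a tracial state. We shall see that $C^*_r(\mathbb F_n)$ is nevertheless shape equivalent to a simple nuclear algebra (Theorem \ref{free}).

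Behind this lies a version of the Elliott classification in which isomorphism is replaced by shape equivalence and nuclearity is no longer assumed. We call $A$ \emph{homotopy nuclear} when its identity map is a direct summand of approximate representations on $l^2(A)$ which can be deformed, in norm and through approximate representations, to a representation by scalar matrices. Let $A$ be unital, separable, simple, exact and $\Z$-stable, with a unique trace, and assume that it satisfies the UCT. Our main result, Theorem \ref{main}, is that $A$ is shape equivalent to a simple unital nuclear algebra if and only if $A$ is homotopy nuclear and its trace is hyperlinear. The Elliott invariant is then a complete shape invariant.

We verify homotopy nuclearity of $C^*_r(G)$ when $G$ carries a conditionally negative definite function $\psi$ with $e^{-\psi}$ summable. If $G$ is also exact and hyperlinear, the existence half of the classification shows that $C^*_r(G)$ is MF (Theorem \ref{groups}). For free groups this is the theorem of Haagerup and Thorbj\o rnsen, obtained here without random matrices. For virtually special groups it follows from the work of Magee and Thomas, \cite{MTh}. Those papers produce genuine finite-dimensional representations, while ours are only approximate. On the other hand we cover all real and complex hyperbolic lattices, and for lattices in $SU(n,1)$, $n\geq 2$, we know of no earlier proof.

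The proof combines several known ideas. Homotopy nuclearity is modelled on the homotopy symmetry of Dadarlat and Loring, \cite{DL}, on its relative version in \cite{MT2}, and on the $K$-nuclearity of Skandalis, \cite{Sk}. The use of Fell's absorption principle along a deformation of representations goes back to Cuntz, \cite{C}, and was applied to extensions in \cite{MT1}. The folding operation used in \cite{MT2} gives a form of Shulman's homotopy lifting theorem, \cite{Sh}; see also \cite{CS}. We use the stable uniqueness theory of Lin and of Dadarlat and Eilers, \cite{L}, \cite{DE1}, \cite{DE2}. Lifting from a tracial ultrapower by means of $KK$-theory is Schafhauser's method, \cite{Sc1}, for proving the quasidiagonality theorem of \cite{TWW}, and he applied it to amalgamated free products in \cite{Sc2}. The new point is that the auxiliary representations which $KK$-theory introduces can be removed by a homotopy, even when they cannot be absorbed.

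\section{Approximate homomorphisms and $KK$-theory}

\subsection{Approximate homomorphisms}\label{approx}
Unless otherwise indicated, $C^*$-algebras other than ideals are unital and non-zero, and $*$-homomorphisms are unital. Traces are tracial states and tensor products are minimal. The algebra $A$ is always separable. For a bounded sequence $x=(x_1,x_2,\dots)$ of operators we set
$$\|x\|=\sum_{i=1}^\infty 2^{-i}\|x_i\|,$$
and all algebraic operations on sequences are performed termwise.

Let $X(E)$ be the convex set of sequences of self-adjoint contractions in a $C^*$-algebra $E$. Its elements will be called \emph{tuples}, and they lift along surjections. Let $P$ be the universal $C^*$-algebra generated by a tuple $\xi$. Each $x\in X(E)$ defines a $*$-homomorphism $c\mapsto c(x)$ from $P$ to $E$. For fixed $c$ the map $x\mapsto c(x)$ is uniformly continuous, with a modulus which does not depend on $E$.

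Fix a generating tuple $a\in X(A)$ and a strictly positive element $r$ in the kernel of the resulting surjection $P\to A$. Any such choices will do. The \emph{defect} of a tuple is $d(x)=\|r(x)\|$, so that the tuples of defect zero are the $*$-homomorphisms out of $A$. For $s>0$ set
$$U_s(E)=\{x\in X(E): d(x)<s\},$$
and write $x\sim_s y$ when $x$ and $y$ are joined by a path in $U_s(E)$. The path can then be chosen \emph{polygonal}, i.e.\ affine on each interval $[\frac jn,\frac{j+1}n]$ for some $n$. We choose $\delta_s>0$ such that
\begin{equation}\label{delta}
\|x-y\|\leq\delta_s\ \Rightarrow\ |d(x)-d(y)|<\tfrac s2 .
\end{equation}

Let $A_s$ be the quotient of $P$ by the ideal generated by $(r-s)_+$. The $*$-homomorphisms out of $A_s$ are the tuples of defect at most $s$, and $A$ is the inductive limit of the $A_s$ as $s\to0$.

The following observation will be referred to as \emph{descent}. Let $E$ be an inductive limit with surjective connecting maps, or an ultraproduct. Lift a polygonal path in $U_s(E)$ by lifting its vertices, with any prescribed lifts of the endpoints. Then the lifted path has defect $<s$ at all sufficiently late stages, respectively in almost all coordinates. Indeed, the defects converge pointwise and are equi-continuous in the path parameter.

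In particular the maps $A_s\to A_{s'}$, $s'<s$, are semiprojective, so the $A_s$ form a shape system. By \cite{B}, $A$ and $B$ are shape equivalent if and only if there are $s_n\downarrow0$, $t_n\downarrow 0$ and $*$-homomorphisms
\begin{equation}\label{zigzag}
A_{s_1}\to B_{t_1}\to A_{s_2}\to B_{t_2}\to\cdots
\end{equation}
such that any two consecutive maps compose to a map homotopic to the quotient map. It is no restriction to require these maps to be unital: a $*$-homomorphism homotopic to a unital one is unital, and $g$ is unital when $g\circ f$ is.

\subsection{Folding}
Let $y:[0,1]\to X(E)$ be polygonal with vertices at the points $j/n$. Let $f_0,\dots,f_n$ be the piecewise affine partition of unity with $f_j(l/n)=\delta_{jl}$. For a positive contraction $h\in E$ set
$$y\langle h\rangle=\sum_{j=0}^n f_j(h)^{1/2}\,y(j/n)\,f_j(h)^{1/2}\in X(E).$$
When $h$ is a scalar this is $y(h)$.

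\begin{lemma}\label{fold}
Let $q:E\to E/J$ be a quotient map, $(e_\lambda)$ a quasi-central approximate unit for $J$, and $(t,c)\mapsto g_t(c)$ a continuous map $[0,1]^2\to[0,1]$. Assume that $d(q(y(t)))<s$ and $d(y(g_t(1)))<s$ for all $t$. Then $t\mapsto y\langle g_t(e_\lambda)\rangle$ is a path in $U_s(E)$ for all large $\lambda$.
\end{lemma}
\begin{proof}
The net $(e_\lambda)$ defines an element $e$ of the algebra of bounded nets in $E$ modulo null nets. It commutes with $E$ and acts as a unit on $J$. In an irreducible representation of $C^*(E,e)$ it is a scalar $c$, and $y\langle g_t(e)\rangle$ has the same image as $y(g_t(c))$. Either $c=1$, or the representation vanishes on $J$. Hence
$$\limsup_\lambda d\big(y\langle g_t(e_\lambda)\rangle\big)\leq\max_{t'}\max\big\{d(y(g_{t'}(1))),\,d(q(y(t')))\big\}<s$$
for each $t$. The paths are equi-continuous, so the lemma follows.
\end{proof}

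\begin{lemma}[cf.\ \cite{Sh}]\label{lift}
Let $q:E\to E/J$ be a quotient map and $x\in U_s(E)$. Every polygonal path in $U_s(E/J)$ starting at $q(x)$ lifts to a path in $U_s(E)$ starting at $x$.
\end{lemma}
\begin{proof}
Choose a polygonal lift $y$ with $y(0)=x$, and use $t\mapsto y\langle t(1-e_\lambda)\rangle$.
\end{proof}

\subsection{Homotopy nuclearity}
Fix a faithful representation of $A$ of infinite multiplicity on a separable Hilbert space $H$. Both the representation and the corresponding tuple are denoted by $\sigma$. For any $B$ we regard $\sigma$ as a tuple in the algebra $\Lb(H_B)$ of adjointable operators on the Hilbert module $H_B=H\otimes B$. The unitary group of $\Lb(H_B)$ is connected, \cite{CuH}. Hence $\sim_s$ makes sense for tuples on any modules isomorphic to $H_B$, independently of the isomorphisms chosen.

\begin{defn}
$A$ is \emph{homotopy nuclear} when for every $s>0$ there is a tuple $a'$ on $H_A$ such that $a\oplus a'\sim_s\sigma$.
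\end{defn}

For tuples on Hilbert $B$-modules we write $x\prec_\epsilon y$ when there is an adjointable isometry $S$ with $\|yS-Sx\|\leq\epsilon$. Such isometries will come from the inequality
\begin{equation}\label{schwarz}
\|y_iS-Sx_i\|^2\leq\|S^*y_i^2S-x_i^2\|+2\|S^*y_iS-x_i\|.
\end{equation}
The direct sum of $m\leq\infty$ copies of $x$ is denoted by $x^{(m)}$.

\begin{lemma}\label{chain}
\begin{enumerate}
\item[i)] If $x\prec_\epsilon y$, then $x^{(\infty)}\oplus y^{(\infty)}$ is within $4\epsilon$ of a unitary conjugate of $y^{(\infty)}$.
\item[ii)] Assume that for every $\epsilon>0$ there is a chain
$$a=x^0\prec_\epsilon x^1\prec_\epsilon\dots\prec_\epsilon x^n=\sigma$$
of tuples of defect zero on countably generated Hilbert $A$-modules. Then $A$ is homotopy nuclear.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Set $p=SS^*$ and $y'=SxS^*+(1-p)y(1-p)$. Then
$$y-y'=(yS-Sx)S^*+S(S^*y-xS^*)(1-p)$$
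has norm at most $2\epsilon$, and $y'^{(\infty)}$ is unitarily equivalent to $x^{(\infty)}\oplus y'^{(\infty)}$.

ii) The tuples $y^j=(x^j\oplus\dots\oplus x^n)^{(\infty)}$ have defect zero, and they act on copies of $H_A$ by Kasparov's stabilisation theorem. When $4\epsilon\leq\delta_s$, i) gives $y^j\sim_s y^{j+1}$. Finally, $y^0\cong a\oplus y^0$ and $y^n\cong\sigma$.
\end{proof}

\begin{lemma}\label{nuc}
Let $A$ be nuclear and $\epsilon>0$. There is an $s>0$ such that $x\prec_\epsilon\sigma$ for all $B$ and all $x\in U_s(B)$. In particular, $A$ is homotopy nuclear.
\end{lemma}
\begin{proof}
Approximate $\id_A$ by $\beta\circ\alpha$, where $\alpha:A\to M_n$ and $\beta:M_n\to A$ are unital and completely positive. Then $\alpha$ is a compression of a representation on a separable Hilbert space, and $\beta(b)=c^*(b\otimes1_n)c$ for a column $c\in A^{n^2}$. By (\ref{schwarz}) and Voiculescu's theorem we get $a\prec_{\epsilon/2}\sigma$.

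The isometry is an element $S\in H_A$. Lift it to $\tilde S\in H_P$. As $s\to0$, the norms over $A_s$ of $\tilde S^*\tilde S-1$ and $\sigma\tilde S-\tilde S\xi$ converge to their norms over $A$. For small $s$ we can therefore normalise $\tilde S(x)$ to the required isometry.
\end{proof}

Set $H^+=\mathbb C\oplus H$ and $\K=\K(H^+)$, and let
$$T(B)=1\otimes\Lb(H^+)+B\otimes\K\ \subseteq\ B\otimes\Lb(H^+).$$
Then $T$ is a functor, and $T(E)\to T(E/J)$ is surjective with kernel $J\otimes\K$.

\begin{lemma}\label{transfer}
Let $A$ be homotopy nuclear and $s>0$. There is an $s'\in(0,s)$ with the following property. For every $B$ and every tuple $\rho$ on $H_B$ with $d(\rho)\leq s'$ there is a tuple $\rho'$ on $H_B$ such that $\rho\oplus\rho'\sim_s\sigma$.
\end{lemma}
\begin{proof}
Let $y$ be a polygonal path in $U_s(\Lb(H_A^+))$ from a scalar tuple unitarily equivalent to $\sigma$ to a tuple $a\oplus a'$. Let $p$ be the projection onto the first summand of $H_A^+=A\oplus H_A$. Choose a quasi-central approximate unit for $A\otimes\K$ with $e_\lambda p=p$. By Lemma \ref{fold}, $t\mapsto y\langle te_\lambda\rangle$ has defect $<s$ for large $\lambda$. This path starts at $y(0)$ and is constant modulo $A\otimes\K$, so it lies in $T(A)$. Since $y\langle e_\lambda\rangle p=py(1)p$, it ends at a tuple $a\oplus a''$.

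Now $T(A)=\varinjlim T(A_{s'})$. By descent there is, for small $s'$, a path in $U_s(T(A_{s'}))$ from $y(0)$ to a tuple $\xi\oplus\xi'$. Apply to it the $*$-homomorphism $\rho\otimes\id:T(A_{s'})\to\Lb(H_B\otimes H^+)$.
\end{proof}

\subsection{Stable existence and uniqueness}
Set
$$Y_s(B)=\{y\in U_s(T(B)):\ y_i-0\oplus\sigma_i\in B\otimes\K\text{ for all }i\}.$$
When $B$ is separable, $y\in Y_s(B)$ and the non-unital representation $0\oplus\sigma$ form a Cuntz pair. Its class $[y]\in KK(A_s,B)$ depends only on the path component of $y$. For $x\in U_s(B)$ the class $[x\oplus\sigma]$ is the class $[x]$ of the $*$-homomorphism $x$. The image in $KK(A_s,B)$ of an element $\kappa\in KK(A,B)$ is denoted by $\kappa_s$.

\begin{prop}\label{stex}
Let $A$ be homotopy nuclear and $B$ separable. Let $\kappa\in KK(A,B)$ satisfy $\kappa_*[1]=[1]$. For every $s>0$ there is a $y\in Y_s(B)$ with $[y]=\kappa_s$.
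\end{prop}
\begin{proof}
Represent $\kappa$ by two unital representations $\varphi,\rho$ on $H_B$ and an operator which, modulo compacts, is a unitary intertwining them. Its index is $[1]$, so as an operator $H_B\to B\oplus H_B$ it has index zero. After addition of degenerate cycles $(\sigma,\sigma,1)$ it is therefore a compact perturbation of a unitary. Thus we may assume that $\varphi$ acts on $H_B^+$, that $\varphi-0\oplus\rho$ is compact and that $\kappa=[\varphi,0\oplus\rho]$.

Add to both $\varphi$ and $\rho$ the tuple $\rho'$ from Lemma \ref{transfer}. The new pair has defect $<s$ and represents $\kappa_s$, and now $\rho\sim_s\sigma$. Apply Lemma \ref{lift} to the second coordinate map of
$$\{(b,c)\in\Lb(H_B^+)\oplus\Lb(H_B):\ b-0\oplus c\in B\otimes\K\}.$$
We get a homotopy of Cuntz pairs for $A_s$, ending at a pair $(y,0\oplus\sigma)$ with $y\in Y_s(B)$.
\end{proof}

For uniqueness we use the following theorem from \cite{DE1}. If $(\varphi,\psi)$ is a Cuntz pair of class zero in the $KK$-group of two separable algebras, there are a representation $\rho$ and unitaries $u_t$, compact perturbations of $1$, such that $u_t(\varphi\oplus\rho)u_t^*-\psi\oplus\rho\to0$ pointwise in norm. When $\varphi$ and $\psi$ are unital we can take $\rho$ to be unital and to act on $H_B$. Indeed, $u_t$ commutes asymptotically with $1\oplus\rho(1)$, so we can cut down by this projection, take polar parts and add a unital scalar representation.

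\begin{prop}\label{stun}
Let $A$ be homotopy nuclear, and let $s'<s$ be as in Lemma \ref{transfer}. Let $B$ be separable and let $y^0,y^1\in Y_{s'}(B)$ have the same class in $KK(A_{s'},B)$. There is a unitary $u\in1+B\otimes\K$ such that $uy^0u^*$ and $y^1$ are joined by a path in $Y_s(B)$.
\end{prop}
\begin{proof}
The quoted theorem gives a tuple $\rho$ with $d(\rho)\leq s'$ and a unitary $v$, a compact perturbation of $1$, such that the segment from $v(y^0\oplus\rho)v^*$ to $y^1\oplus\rho$ has defect $<s$. After adding $\rho'$ we may assume that $\rho\sim_s\sigma$, by a polygonal path $\rho(t)$. The unitary $v$ is homotopic, through unitary compact perturbations of $1$, to one of the form $u\oplus1$. Replace $y^0$ by $uy^0u^*$. Then $y^0\oplus\rho$ and $y^1\oplus\rho$ are joined by a path of defect $<s$ which is constant modulo compacts.

This path belongs to $U_s(E)$, where $E$ is the algebra of continuous functions $[0,1]\to\Lb(H_B^+\oplus H_B)$ which are constant modulo compacts. Evaluation at the endpoints maps $E$ onto the algebra of pairs with compact difference. Lift the path $(y^0\oplus\rho(t),y^1\oplus\rho(t))$ by Lemma \ref{lift}. At $t=1$ we get a path from $y^0\oplus\sigma$ to $y^1\oplus\sigma$, of defect $<s$ and constant modulo compacts.

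It remains to remove the extra summand. Write $\sigma=\gamma^{(\infty)}$. After an arbitrarily small perturbation, both $y^j$ have the form $z^j\oplus\gamma^{(\infty)}$, where $z^j$ acts on $B$ and the first $n$ copies of the space of $\gamma$. Choose a unitary $H^+\oplus H\to H^+$ which is the identity on that part and carries the remaining $\gamma^{(\infty)}\oplus\sigma$ to $\gamma^{(\infty)}$. It conjugates our path to a path in $Y_s(B)$ from $y^0$ to $y^1$.
\end{proof}

\subsection{A key lemma}
We must now get rid of the infinite summand $\sigma$. This is possible when the part of $\sigma$ which has been perturbed can be copied into the first summand, away from the perturbation. Let $Q$ be the projection of $H^+$ onto $H$. A \emph{row} over $E$ is an element $V\in E\otimes\K$ with $V=(1-Q)VQ$.

\begin{lemma}\label{key}
Let $y\in Y_{s/2}(E)$ and $x\in X(E)$, and set $k=y-x\oplus\sigma$. Let $V$ be a contractive row such that
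$$\|xV-V\sigma\|\leq\epsilon,\qquad\|V^*k\|\leq\epsilon,\qquad\|(Q-V^*V)k\|\leq\epsilon,$$
where $12\epsilon\leq\delta_s$. There is an $x'\in U_s(E)$ such that $y$ and $x'\oplus\sigma$ are joined by a path in $Y_s(E)$. Furthermore, $\|x'-x\|\leq2\epsilon$ in every quotient of $E$ over which $k$ vanishes.
\end{lemma}
\begin{proof}
Set $w_t=\exp(\frac{\pi t}2(V-V^*))\in1+E\otimes\K$ and $w=w_1$. The commutator of $V-V^*$ with $x\oplus\sigma$ has norm at most $\epsilon$, so
\begin{equation}\label{comm}
\|w(x\oplus\sigma)w^*-x\oplus\sigma\|\leq2\epsilon .
\end{equation}
The power series gives
$$Qw=f(|V|)(Q-V^*V)-g(|V|)V^*,$$
where $f(t)=\cos(\frac{\pi t}2)/(1-t^2)$ and $g(t)=\sin(\frac{\pi t}2)/t$. Both functions are continuous and bounded by $2$ on $[0,1]$. Hence $\|Qwk\|\leq4\epsilon$, and therefore $\|Qwyw^*-0\oplus\sigma\|\leq6\epsilon$.

Let $x'$ be the compression of $wyw^*$ by $1-Q$. Since $wyw^*$ is self-adjoint we get $\|wyw^*-x'\oplus\sigma\|\leq12\epsilon$. By (\ref{delta}) the path $w_tyw_t^*$, followed by a segment, has the required property. The last assertion follows from (\ref{comm}).
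\end{proof}

The rows will be supplied by the next lemma, a variant of the absorption theorems in \cite{L} and \cite{DE2}.

\begin{lemma}\label{contain}
Let $A$ be exact and $\epsilon>0$.
\begin{enumerate}
\item[i)] If $A\subseteq C$ and $C$ is simple, then $\sigma\prec_\epsilon a^{(\infty)}$ over $C$.
\item[ii)] If $A$ is simple, there is an $s>0$ such that $\sigma\prec_\epsilon x^{(\infty)}$ for all $B$ and all $x\in U_s(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be simple. We claim that every unital completely positive map $\alpha:C\to M_n\subseteq M_n(C)$ is a pointwise limit of maps $b\mapsto c^*b^{(m)}c$, where the $c\in M_{m,n}(C)$ are isometries.

Suppose first that $\alpha$ is a pure state. By excision, \cite[Theorem 1.4.10]{BO}, there is a positive $e$ of norm one with $ebe\approx\alpha(b)e^2$ on a given finite set. We may assume that $ee_0=e_0$ for a non-zero positive $e_0$. Write $1=\sum_jb_j^*e_0^2b_j$ and take $c=(e_0b_j)_j$. Convex combinations give the claim for all states. For general $\alpha$, apply this to the state $(b_{kl})\mapsto\frac1n\sum_{k,l}\alpha(b_{kl})_{kl}$ of $M_n(C)$ and compress to the first corner. We get elements $c_{jk}\in C$ with $\alpha(b)_{kl}\approx\sum_jc_{jk}^*bc_{jl}$, and it remains only to normalise $c$.

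Since $A$ is exact, $\sigma$ is a pointwise norm limit of maps $b\mapsto W^*(\alpha(b)\otimes1)W$, with $\alpha:A\to M_n$ unital and completely positive and $W:H\to\mathbb C^n\otimes l^2$ an isometry, \cite[Theorem 3.9.1]{BO}. Fix a sufficiently good approximation. Let $x$ be a tuple and $c$ an isometric matrix such that
$$c^*x_i^{(m)}c\approx\alpha(a_i),\qquad c^*(x_i^2)^{(m)}c\approx\alpha(a_i^2)$$
for sufficiently many $i$. By (\ref{schwarz}), the isometry $(c\otimes1)W$ shows that $\sigma\prec_\epsilon x^{(\infty)}$.

In case i) the matrix $c$ is given by the claim, after extending $\alpha$ to $C$. In case ii) choose it over $C=A$ and lift it to $P$. The finitely many estimates persist over $A_s$ when $s$ is small, so we can evaluate at $x$ and normalise.
\end{proof}

We shall use the conclusion in a truncated form. Assume that $\sigma\prec_\epsilon x^{(\infty)}$ by an isometry $S$, and let $p\leq Q$ be a scalar projection of finite rank. Choose a positive contraction $b$ of finite rank on $H$ with $bp=p$ and $\|b\sigma-\sigma b\|\leq\epsilon$. Since $Sb$ is compact, its first $m$ coordinates are, for all large $m$, rows $V_1,\dots,V_m$ such that
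\begin{equation}\label{rows}
\sum_jV_j^*V_j\leq Q,\qquad
\Big\|\Big(Q-\sum_jV_j^*V_j\Big)p\Big\|<\epsilon,\qquad
\big\|(xV_j-V_j\sigma)_{j=1}^m\big\|\leq2\epsilon .
\end{equation}
In the last expression the $m$ entries are arranged as a column.

\subsection{Existence and uniqueness}
Let $\R$ be the hyperfinite II$_1$ factor and $\omega$ a free ultrafilter on $\mathbb N$. A trace on $A$ is \emph{hyperlinear} when it is induced by a $*$-homomorphism $A\to\R^\omega$. For an algebra with a unique trace, strict comparison will mean strict comparison with respect to that trace.

\begin{thm}\label{exist}
Let $A$ be exact and homotopy nuclear, satisfy the UCT and have a faithful hyperlinear trace $\tau_A$. Let $B$ be separable, simple and infinite-dimensional, with a unique trace $\tau_B$ and strict comparison. Let $\kappa\in KK(A,B)$ satisfy $\kappa_*[1]=[1]$ and $\tau_{B*}\circ\kappa_*=\tau_{A*}$ on $K_0(A)$.

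For every $s>0$ there is an $x\in U_s(B)$ with $[x]=\kappa_s$. We can arrange that $\tau_B(c(x))$ is arbitrarily close to $\tau_A(c(a))$ for $c$ in a given finite subset of $P$.
\end{thm}
\begin{proof}
Let $E$ be the norm ultrapower of $B$ and $J$ the ideal of elements of $2$-norm zero. Then $M=E/J$ is the tracial ultrapower of a II$_1$ factor. It contains $B$, and it contains $\R^\omega$ and hence also $\R^\omega\,\overline\otimes\,\R$. We obtain a trace-preserving embedding $\theta$ of $A$ into a subfactor $M_0\subseteq M$ whose relative commutant contains $\R$. We write $\theta$ also for the corresponding tuple.

\emph{Step 1: moving the perturbation into $J$.} Since $K_0(M)=\mathbb R$ and $K_1(M)=0$, there is a separable subalgebra $C\subseteq M$, containing $B$ and $\theta(A)$, such that $K_1(C)=0$ and the trace embeds $K_0(C)$ as a divisible subgroup of $\mathbb R$. By the UCT, $KK(A,C)=\operatorname{Hom}(K_0(A),K_0(C))$. Hence $\kappa$ and $\theta$ define the same element of $KK(A,C)$.

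Let $s'$ correspond to $s/2$ in Lemma \ref{transfer}. By Proposition \ref{stex} there is a $y^0\in Y_{s'}(B)$ of class $\kappa_{s'}$. By Proposition \ref{stun}, and because $K_1(C)=0$, it is joined to $\theta\oplus\sigma$ in $Y_{s/2}(M)$. Apply Lemma \ref{lift} to $T(E)\to T(M)$. We find that $y^0$ is joined in $Y_{s/2}(E)$ to a tuple
$$y=x\oplus\sigma+k,$$
where $x\in X(E)$ lifts $\theta$ and $k_i\in J\otimes\K$ for all $i$.

\emph{Step 2: construction of a row.} Let $120\epsilon\leq\delta_s$. Choose a positive contraction $e\in J$ and a scalar projection $p\leq Q$ of finite rank with
$$\|(1-e)k\|\leq\epsilon,\qquad\|(Q-p)k\|\leq\epsilon .$$
By Lemma \ref{contain} i) there are rows $V_1,\dots,V_m$ over $M_0$ which satisfy (\ref{rows}) for $\theta$. Let $(e_{jl})$ be the matrix units of a unital copy of $M_m$ in $M_0'\cap M$. Lift $\sum_je_{j1}V_j$ to a contractive row $W$ over $E$, and lift $e_{11}$ to a positive contraction $f\in E$. By (\ref{rows}), a sufficiently late element $e'$ of an approximate unit for $J$ satisfies
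\begin{gather*}
\|(xW-W\sigma)(1-e')\|\leq3\epsilon,\qquad\|kW(1-e')\|\leq\epsilon,\\
\|p(f-W^*W)(1-e')\|\leq\epsilon .
\end{gather*}

Represent $e,e',f$ by sequences of positive contractions in $B$, and set
$$c_n=\big(\epsilon^2-(1-f_n)^2-{e'_n}^2\big)_+ .$$
Along $\omega$ we have $\tau_B(c_n)\to\epsilon^2/m$ and $\tau_B(e_n)\to0$. By strict comparison, $(e_n-\frac\epsilon2)_+$ is Cuntz below $c_n$ for almost all $n$. Hence there are $z_n\in\overline{c_nB}$ with $z_n^*z_n=(e_n-\epsilon)_+$. They define a contraction $z\in E$ such that
$$\|z^*z-e\|\leq\epsilon,\qquad\|(1-f)z\|\leq\epsilon,\qquad\|e'z\|\leq\epsilon .$$
Set $V=W(z\otimes1)$. Since $z\otimes1$ commutes with $\sigma$ and $p$, and $\|k\|\leq2$, we find that
$$\|xV-V\sigma\|\leq5\epsilon,\qquad\|V^*k\|\leq3\epsilon,\qquad\|V^*Vp-ep\|\leq4\epsilon .$$
The last estimate gives $\|(Q-V^*V)k\|\leq10\epsilon$.

\emph{Step 3: conclusion.} By Lemma \ref{key}, $y^0$ is joined in $Y_s(E)$ to a tuple $x'\oplus\sigma$, where the image of $x'$ in $M$ is within $20\epsilon$ of $\theta$. The algebra $T(E)$ embeds in the ultrapower of $T(B)$. By descent, $y^0$ is therefore joined in $Y_s(B)$ to $x'^{\,n}\oplus\sigma$ for almost all coordinates $x'^{\,n}\in X(B)$ of $x'$. These have class $\kappa_s$. The assertion about traces follows by taking $\epsilon$ small.
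\end{proof}

We shall use the following facts from \cite{R} about the Jiang--Su algebra $\Z$. It contains a positive contraction whose spectral distribution is Lebesgue measure on $[0,1]$. A simple, finite, $\Z$-stable algebra has stable rank one, and if it is exact it has strict comparison. Recall also that $U(B)/U_0(B)\cong K_1(B)$ when $B$ has stable rank one, \cite{Ri}.

\begin{thm}\label{unique}
Let $A$ be simple, exact and homotopy nuclear. Let $B$ be separable, simple, finite and $\Z$-stable. For every $s>0$ there is an $s'\in(0,s)$ with the following property. If $x^0,x^1\in U_{s'}(B)$ have the same class in $KK(A_{s'},B)$, then $ux^0u^*\sim_sx^1$ for some unitary $u\in B$.
\end{thm}
\begin{proof}
Let $72\epsilon\leq\delta_s$. Choose $s'$ so small that Proposition \ref{stun} applies with $s/2$ and Lemma \ref{contain} ii) applies with $\epsilon$. Every unitary in $1+B\otimes\K$ is homotopic to one of the form $u\oplus1$ with $u\in B$. After conjugating $x^0$ we therefore have a path in $Y_{s/2}(B)$ from $x^0\oplus\sigma$ to $x^1\oplus\sigma$. Regard it as a tuple over $C([0,1],B)$ and write it as
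$$y=x\oplus\sigma+k,$$
where $x(t)=(1-t)x^0+tx^1$ and $k(0)=k(1)=0$. Choose a scalar projection $p\leq Q$ of finite rank with $\|(Q-p)k\|\leq\epsilon$. For $i=0,1$ choose rows $V_1^i,\dots,V_m^i$ which satisfy (\ref{rows}) for $x^i$. Then
\begin{equation}\label{three}
\Big\|\Big(Q-\sum_jV_j^{i*}V_j^i\Big)k\Big\|\leq3\epsilon .
\end{equation}

We now run the path $y$ on a small part of $\Z$ at a time. Let $c\in\Z$ be a positive contraction with Lebesgue distribution, let $N>60m$, and set
$$h_t=\min\{1,N(t-c)_+\},\qquad t\in I=[0,1+\tfrac1N].$$
This is a path from $0$ to $1$. The formula $f\otimes b\mapsto(t\mapsto b\otimes f(h_t))$ defines a $*$-homomorphism from $C([0,1],B)$ to $E=C(I,B\otimes\Z)$. Denote the images of $y,x,k$ by $y(h),x(h),k(h)$.

Let $g_0,\dots,g_{N+1}$ be the piecewise affine partition of unity on $I$ with $g_l(l/N)=1$. Let $c_l$ be a positive contraction given by a function of $c$ which equals $1$ on $[\frac{l-2}N,\frac{l+1}N]$ and vanishes outside $[\frac{l-3}N,\frac{l+2}N]$. When $l\leq N/2$, set $i(l)=0$ and let $O_l$ be $(0.7,0.8)$ or $(0.8,0.9)$ according to the parity of $l$. When $l>N/2$, set $i(l)=1$ and let $O_l$ be $(0.1,0.2)$ or $(0.2,0.3)$ in the same way. Then $O_l\cap O_{l+1}=\emptyset$.

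There is a function of $c$ which acts as a unit on $c_l$ and whose support has measure at most $6/N<1/(10m)$. Strict comparison in $\Z$ therefore gives elements $v_{l1},\dots,v_{lm}$ in the closed right ideal generated by $\{f(c):f\in C_0(O_l)\}$ such that $v_{lj}^*v_{lj'}=\delta_{jj'}c_l$. When $g_l(t)\neq0$ we have
\begin{equation}\label{support}
h_tv_{lj}=i(l)v_{lj},\qquad c_lk(h_t)=k(h_t).
\end{equation}
Define a row over $E$ by
$$V(t)=\sum_lg_l(t)^{1/2}\sum_{j=1}^mV_j^{i(l)}\otimes v_{lj}.$$
At most two consecutive values of $l$ contribute, and their ranges are orthogonal. Hence
$$V(t)^*V(t)=\sum_lg_l(t)\sum_jV_j^{i(l)*}V_j^{i(l)}\otimes c_l\leq Q .$$
By the first identity in (\ref{support}), $V^*k(h)=0$, and $x(h)V-V\sigma$ is obtained from $V$ by replacing each $V_j^i$ by $x^iV_j^i-V_j^i\sigma$. The same orthogonality and (\ref{rows}) show that it has norm at most $4\epsilon$. The second identity in (\ref{support}) and (\ref{three}) give $\|(Q-V^*V)k(h)\|\leq6\epsilon$.

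Lemma \ref{key} now yields a path in $U_s(B\otimes\Z)$ whose endpoints are within $12\epsilon$ of $x^0\otimes1$ and $x^1\otimes1$. Thus $x^0\otimes1\sim_sx^1\otimes1$. There are isomorphisms $\Phi_n:B\otimes\Z\to B$ with $\Phi_n(b\otimes1)\to b$ for all $b\in B$, \cite{TW}. It follows that $x^0\sim_sx^1$.
\end{proof}

\section{Shape equivalence}

Say that $A$ has the \emph{uniqueness property} when for every $s>0$ there is an $s'\in(0,s)$ such that every $x\in U_{s'}(A)$ with $[x]=[a]$ in $KK(A_{s'},A)$ satisfies $uxu^*\sim_sa$ for some unitary $u\in A$.

\begin{lemma}\label{inter}
Let $A$ and $B$ be separable, simple, infinite-dimensional, exact and homotopy nuclear. Assume that each satisfies the UCT and has strict comparison, the uniqueness property, and a unique trace which is hyperlinear. If there is an isomorphism $K_*(A)\cong K_*(B)$ which respects the units and the traces, then $A$ and $B$ are shape equivalent.
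\end{lemma}
\begin{proof}
By the UCT the isomorphism is induced by an invertible element $\kappa\in KK(A,B)$. We construct (\ref{zigzag}) recursively. Primes refer to the uniqueness properties of $A$ and $B$.

Assume that we have a map $f_n:A_{s_n'}\to B_{t_n}$ of defect $<s_n'$ whose composition with $B_{t_n}\to B$ has class $\kappa_{s_n'}$. For $n=1$ such a map is provided by Theorem \ref{exist} and descent. Theorem \ref{exist} gives a map $g:B_{t_n'}\to A$ of defect $<t_n'$ and class $(\kappa^{-1})_{t_n'}$. We suppress the quotient map $B_{t_n}\to B_{t_n'}$. Then $[g\circ f_n]=[a]$ in $KK(A_{s_n'},A)$. After conjugating $g$ by a unitary, which does not change its class, we have $g\circ f_n\sim_{s_n}a$.

By descent, applied first to $g$ and then to this path, there are $s_{n+1}<s_n/2$ and a lift $g_n:B_{t_n'}\to A_{s_{n+1}}$ of $g$, of defect $<t_n'$, such that $g_n\circ f_n$ is homotopic to the quotient map as a map on $A_{s_n}$. Now exchange the roles of $A$ and $B$ to obtain $f_{n+1}$.
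\end{proof}

We call a unital algebra \emph{classifiable} when it is separable, simple, nuclear and $\Z$-stable and satisfies the UCT.

\begin{thm}\label{main}
Let $A$ be a unital, separable, simple, exact, $\Z$-stable $C^*$-algebra which satisfies the UCT and has a unique trace $\tau$. The following are equivalent.
\begin{enumerate}
\item[i)] $A$ is shape equivalent to a simple unital nuclear $C^*$-algebra.
\item[ii)] $A$ is homotopy nuclear and $\tau$ is hyperlinear.
\item[iii)] $A$ is shape equivalent to a classifiable $C^*$-algebra with the same Elliott invariant.
\end{enumerate}
\end{thm}
\begin{proof}
ii) $\Rightarrow$ iii). By strict comparison the order on $K_0(A)$ is the strict order defined by $\tau$. Elliott's theorem on the range of the invariant, \cite{E}, followed by tensoring with $\Z$, gives a classifiable algebra $N$ with the same invariant as $A$. It is homotopy nuclear by Lemma \ref{nuc}, and its trace is hyperlinear by Connes' theorem. Both $A$ and $N$ have the uniqueness property by Theorem \ref{unique}, so Lemma \ref{inter} applies.

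iii) $\Rightarrow$ i) is trivial.

i) $\Rightarrow$ ii). Let $N$ be the nuclear algebra, and let $d_N$ and $\sigma_N$ be its defect function and scalar tuple. The maps in (\ref{zigzag}) give $*$-homomorphisms from each of $A$ and $N$ to the norm ultrapower of the other. Hence $N$ has a trace. Being nuclear, it admits a $*$-homomorphism to $\R$. We obtain a $*$-homomorphism $A\to\R^\omega$, which must induce $\tau$.

Let $s>0$. From (\ref{zigzag}) we get $s_1<s$, a map $f:A_{s_1}\to N_t$, and tuples $w\in X(A)$ with $d_N(w)$ arbitrarily small such that $w\circ f\sim_sa$. Let $\epsilon>0$. By Lemmas \ref{nuc} and \ref{contain} ii), applied to $N$, we can choose $w$ such that
$$w\prec_\epsilon\sigma_N,\qquad\sigma_N\prec_\epsilon w^{(\infty)} .$$
By Lemma \ref{chain} i), $w^{(\infty)}\oplus\sigma_N$ is within $4\epsilon$ of a conjugate of $\sigma_N$. Applying the representation $\sigma$ to the coefficients gives $\sigma(w)\prec_\epsilon\sigma_N\prec_\epsilon\sigma(w)$. Both tuples have infinite multiplicity, so by the same lemma $\sigma(w)$ is within $8\epsilon$ of a conjugate of $\sigma_N$.

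The map $v\mapsto v\circ f$ is uniformly continuous on tuples with $d_N(v)\leq t$, and its values have defect at most $s_1<s$. For small $\epsilon$ it follows that
$$a^{(\infty)}\oplus(\sigma_N\circ f)\ \sim_s\ (w^{(\infty)}\oplus\sigma_N)\circ f\ \sim_s\ \sigma_N\circ f\ \sim_s\ \sigma(w\circ f)\ \sim_s\ \sigma .$$
Thus $A$ is homotopy nuclear.
\end{proof}

\begin{cor}\label{class}
Two algebras which satisfy the hypotheses and the equivalent conditions of Theorem \ref{main} are shape equivalent if and only if their Elliott invariants are isomorphic.
\end{cor}
\begin{proof}
Sufficiency follows from Lemma \ref{inter} and Theorem \ref{unique}. Conversely, (\ref{zigzag}) induces an isomorphism of $K$-theory which preserves the unit and the positive cone. By strict comparison these determine the pairing with the trace.
\end{proof}

Recall that a separable $C^*$-algebra is \emph{MF} when it embeds in $\prod_nM_{k_n}/\bigoplus_nM_{k_n}$ for some sequence $(k_n)$. The next result requires neither simplicity nor $\Z$-stability.

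\begin{thm}\label{MF}
Let $A$ be exact and homotopy nuclear, satisfy the UCT and have a faithful hyperlinear trace $\tau$. Then $A$ is MF, and the embedding can be chosen so that the normalised matrix traces converge to $\tau$.
\end{thm}
\begin{proof}
Let $B$ be the simple AF-algebra whose ordered $K_0$-group is the rational span of $\tau_*(K_0(A))$ in $\mathbb R$, with order unit $1$. By the UCT, $\tau_*$ is induced by an element of $KK(A,B)$. Theorem \ref{exist} gives tuples $x^n\in X(B)$ with $d(x^n)\to0$ and $\tau_B(c(x^n))\to\tau(c(a))$ for all $c\in P$. Move $x^n$ slightly into a finite-dimensional subalgebra, and embed that subalgebra in a matrix algebra with a small change of the trace. The resulting $*$-homomorphism $A\to\prod_nM_{k_n}/\bigoplus_nM_{k_n}$ induces $\tau$, and is therefore injective.
\end{proof}

\section{Reduced group $C^*$-algebras}

We consider countable groups $G$ which satisfy the following condition.
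\begin{enumerate}
\item[(S)] There is a conditionally negative definite function $\psi:G\to[0,\infty)$ with $\psi(1)=0$ and $\sum_{g\in G}e^{-\psi(g)}<\infty$.
\end{enumerate}
Such a group has the Haagerup property, so $C^*_r(G)$ satisfies the UCT by a theorem of Tu, \cite{T}.

\begin{prop}\label{hn}
Assume that $G$ satisfies (S) and that $N$ is separable and nuclear. Then $A=C^*_r(G)\otimes N$ is homotopy nuclear.
\end{prop}
\begin{proof}
Let $\epsilon>0$. By Schoenberg's theorem $e^{-t\psi}$ is positive definite for every $t>0$. Let $\nu$ be its cyclic representation, on $H_\nu$ and with cyclic vector $\eta$. By Fell's absorption principle there are $*$-homomorphisms
$$\varphi_j:A\to A\otimes\Lb(H_\nu^{\otimes j}),\qquad\lambda_g\otimes b\mapsto\lambda_g\otimes b\otimes\nu(g)^{\otimes j},$$
with $\varphi_0=\id_A$. The isometry $S:\zeta\mapsto\zeta\otimes\eta$ satisfies
$$\|\varphi_{j+1}(\lambda_g\otimes b)S-S\varphi_j(\lambda_g\otimes b)\|\leq\|b\|\,\|\nu(g)\eta-\eta\| .$$
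We can therefore fix $t$ so small that $\varphi_j(a)\prec_\epsilon\varphi_{j+1}(a)$ for all $j$.

Since $\sqrt\psi$ is subadditive, $\psi(hgh')\geq\frac12\psi(g)-C$ with $C$ depending only on $h$ and $h'$. When $nt\geq1$, the coefficients of $\nu^{\otimes n}$ at the vectors $\nu(h_1)\eta\otimes\dots\otimes\nu(h_n)\eta$ are therefore square-summable. Hence $\nu^{\otimes n}$ is contained in a multiple of the regular representation. The unitary
$$c\otimes\delta_h\mapsto(\lambda_h^{-1}\otimes1)c\otimes\delta_h$$
on $A\otimes l^2(G)$ carries $\lambda_g\otimes b\otimes\lambda_g$ to $1\otimes b\otimes\lambda_g$. Thus $\varphi_n$ is contained in the infinite multiple $\varphi$ of the representation $\lambda_g\otimes b\mapsto1\otimes b\otimes\lambda_g$.

Lemma \ref{nuc}, applied to $N$, gives isometries which approximately intertwine $\varphi$ with a multiple of the scalar representation $\lambda\otimes\sigma_N$. By Voiculescu's theorem, $\varphi(a)\prec_\epsilon\sigma$. Lemma \ref{chain} ii) completes the proof.
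\end{proof}

Recall that $G$ is hyperlinear when the canonical trace on $C^*_r(G)$ is. Residually finite groups are hyperlinear, and so are increasing unions of such groups.

\begin{thm}\label{groups}
Let $G$ be an exact hyperlinear group which satisfies (S). Then $C^*_r(G)$ is MF. If $C^*_r(G)$ is simple with a unique trace, then $C^*_r(G)\otimes\Z$ is shape equivalent to a classifiable $C^*$-algebra.
\end{thm}
\begin{proof}
Combine Proposition \ref{hn} with Theorems \ref{MF} and \ref{main}.
\end{proof}

\begin{cor}\label{examples}
Theorem \ref{groups} applies to
\begin{enumerate}
\item[i)] every discrete subgroup of a finite product of groups of the form $SO(n,1)$, $SU(n,1)$ and $SL_2(\mathbb Q_p)$, and
\item[ii)] every hyperlinear group which acts properly and cocompactly on a CAT(0) cube complex.
\end{enumerate}
\end{cor}
\begin{proof}
The distance is a conditionally negative definite kernel on real and complex hyperbolic spaces, \cite{FH}. So is the combinatorial distance on a CAT(0) cube complex, and in particular on a tree, \cite{NR}. Let $\psi(g)$ be the displacement of a base point, summed over the factors in case i). The number of $g$ with $\psi(g)\leq R$ grows at most exponentially in $R$, so a multiple of $\psi$ satisfies (S). The groups in i) are exact by \cite{GHW} and locally residually finite by Malcev's theorem. Those in ii) are exact by \cite{CN}.
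\end{proof}

For free groups the factor $\Z$ is not needed. Let $2\leq n<\infty$ and $A=C^*_r(\mathbb F_n)$, with canonical generators $u_1,\dots,u_n$. This algebra is simple with a unique trace, and it has stable rank one, \cite{DHR}. It was proved in \cite{AGKP} that $A$ has strict comparison and is selfless in the sense of Robert, \cite{Ro}. Thus the diagonal embedding of $A$ in a norm ultrapower extends from the first factor to the reduced free product $A*_rA$.

A sequence of finite families in tracial $C^*$-algebras \emph{converges strongly} when the norms and traces of all $*$-polynomials converge. By a theorem of Skoufranis, \cite{Sko}, reduced free products with respect to faithful traces preserve strong convergence.

\begin{lemma}\label{freeun}
$C^*_r(\mathbb F_n)$ has the uniqueness property.
\end{lemma}
\begin{proof}
Identify a family $v=(v_1,\dots,v_n)$ of unitaries with the tuple formed by their real and imaginary parts, followed by zeros, and take $a=(u_1,\dots,u_n)$. Let $x\in U_{s'}(A)$ have class $[a]$. When $s'$ is small, $x$ is close to such a family $v$, of small defect, with $[v_j]=[u_j]$ in $K_1(A)$. By stable rank one there are paths $w_j(t)$ of unitaries in $A$ from $v_j$ to $u_j$.

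Let $h_j\in A*_rA$ be a continuous real function of the $j$th generator of the second factor, uniformly distributed on $[-\pi,\pi]$. Join $v$ to $a$ in $A*_rA$ by the three paths
$$\big(v_je^{ith_j}\big)_j,\qquad\big(w_j(t)e^{ih_j}\big)_j,\qquad\big(u_je^{i(1-t)h_j}\big)_j .$$
The last two consist of free Haar unitaries. They have defect zero because the trace is faithful.

The first path has defect $<s$ when $d(v)$ is small enough. Otherwise there are $v^k$ with $d(v^k)\to0$ and $t_k\to t$ such that $(v^k_je^{it_kh_j})_j$ has defect at least $s$. Since $A$ is simple with a unique trace, $v^k$ converges strongly to $a$. By Skoufranis' theorem, $(v^k_je^{it_kh_j})_j$ converges strongly to $(u_je^{ith_j})_j$, which has defect zero. This is a contradiction.

Hence $v\sim_sa$ in the ultrapower of $A$, and by descent also in $A$.
\end{proof}

\begin{thm}\label{free}
For $2\leq n<\infty$ the algebra $C^*_r(\mathbb F_n)$ is shape equivalent to a classifiable $C^*$-algebra $N$ with a unique trace, $(K_0(N),[1])=(\mathbb Z,1)$ and $K_1(N)=\mathbb Z^n$.
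\end{thm}
\begin{proof}
These are the $K$-groups of $C^*_r(\mathbb F_n)$, \cite{PV}, and $N$ exists by \cite{E}. A multiple of the word length satisfies (S). The hypotheses of Lemma \ref{inter} hold for $C^*_r(\mathbb F_n)$ by Proposition \ref{hn}, Lemma \ref{freeun} and the facts quoted above. They hold for $N$ as in the proof of Theorem \ref{main}.
\end{proof}

By \cite{D} there are therefore asymptotic homomorphisms $C^*_r(\mathbb F_n)\to N$ and $N\to C^*_r(\mathbb F_n)$ which are homotopy inverse to each other. So the algebra of Haagerup and Thorbj\o rnsen does belong to the class singled out in \cite{MT2}.

We do not know whether (S) can be weakened to the Haagerup property in Theorem \ref{groups}, or whether the factor $\Z$ there can always be omitted.

\end{document}
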